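\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\pleq}{\preccurlyeq}
\newcommand{\pgeq}{\succcurlyeq}
\DeclareMathOperator{\tr}{tr}
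\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}

\title{Langevin couplings for log-concave ground states and\\ the entanglement area law in anharmonic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove area laws for the ground state entanglement entropy of quantum lattice oscillators with convex interactions, with no smallness assumption on the anharmonicity. For pinned oscillators on any graph of bounded degree, the entropy of every region is at most a constant times the size of its boundary. Our main result concerns the anharmonic crystal in dimension $d\ge2$, whose spectral gap closes when the pinning is removed. We show that the entropy of every region is bounded above and below by constant multiples of its boundary, uniformly in the gap. This extends the area law of the massless harmonic lattice to interacting systems. The proof adapts an anisotropic coupling of Langevin dynamics due to Khudiakova, Maas and Pedrotti.
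\end{abstract}

\tableofcontents

\section{Introduction}

In a typical state of a quantum lattice system, the entanglement entropy between a region and the rest of the lattice grows like the volume of the region. For ground states of local Hamiltonians it is expected to grow only like the boundary. This is the \emph{area law}; see \cite{ECP} for a survey.

The area law was discovered for \emph{coupled harmonic oscillators}, by Bombelli, Koul, Lee and Sorkin \cite{BKLS} and by Srednicki \cite{Sre}. Srednicki's computation concerns the massless field, which has no spectral gap. Proofs for harmonic lattices came later \cite{PEDC,CEPD,CEP}. They use that the ground state is Gaussian, so that the entropy is an explicit function of its covariance.

A second landmark is \emph{Hastings' theorem} \cite{Has}, which gives the area law for gapped spin chains with a unique ground state. It needs no exact solution, but it depends on the gap and on the one-dimensional geometry.

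\subsection{Entanglement of oscillator systems with convex potentials}

We study systems that are neither Gaussian nor one-dimensional, and whose gap may tend to zero. The property that replaces these assumptions is convexity of the potential.

Let $\Lambda$ be a finite graph, with an oscillator $q_x\in\R^n$ at each vertex. On the configuration space $\X=(\R^n)^\Lambda$ consider the Hamiltonian
\[
H=-\tfrac12\Delta_q+U(q).
\]
For the potentials below, $H$ has a unique positive normalised ground state $\Psi\in L^2(\X)$. Given $A\subset\Lambda$, write $q=(q',q'')$ for the variables in $A$ and in $A^c$. The reduced density matrix and the \emph{entanglement entropy} of $A$ are
\[
\rho_A(q',\tilde q')=\int\Psi(q',q'')\Psi(\tilde q',q'')\dd q'',
\qquad
S(A)=-\Tr\rho_A\log\rho_A .
\]
We write $\partial A$ for the set of edges joining $A$ to $A^c$. Our method is simplest for pinned oscillators, where it gives the following result.

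\begin{theorem}[Area law for pinned oscillators]\label{thm:pinned}
Let $\Lambda$ have maximal degree at most $D\geq1$, and let $U(q)=U_0(q)+\sum_xV_x(q_x)$, where
\begin{enumerate}[(i)]
\item $U_0\in C^2(\X)$ satisfies $I\pleq\nabla^2U_0\pleq\kappa^2I$, and $\partial_{q_x}\partial_{q_y}U_0=0$ whenever $x\ne y$ are not adjacent;
\item each $V_x\colon\R^n\to\R$ is convex.
\end{enumerate}
Then there is $C<\infty$, depending only on $n$, $D$ and $\kappa$, such that
\[
S(A)\le C\,|\partial A|\qquad\text{for all }A\subset\Lambda .
\]
\end{theorem}

The lower bound $I$ in (i) is a normalisation: a dilation of the variables multiplies $\nabla^2U$ by any given constant and does not change $S(A)$. Thus the theorem applies to the lattice $|\phi|^4$ Hamiltonian with positive bare mass in every dimension, with a constant that does not depend on the quartic coupling.

\subsection{Application to the gapless anharmonic crystal}

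The Hamiltonians in Theorem \ref{thm:pinned} have a uniform spectral gap. A crystal has acoustic phonons of arbitrarily low energy, so it has none. Let $\Lambda=(\Z/L\Z)^d$ and
\begin{equation}\label{eq:crystal}
U(q)=\sum_{x\in\Lambda}\sum_{i=1}^dW_i(q_{x+e_i}-q_x)+\sum_{x\in\Lambda}V(q_x),
\end{equation}
where $W_i,V\in C^2(\R^n)$ satisfy, for some $\kappa\ge1$ and $m>0$,
\begin{equation}\label{eq:crystal-ass}
I\pleq\nabla^2W_i\pleq\kappa^2I,\qquad m^2I\pleq\nabla^2V\pleq\kappa^2m^2I .
\end{equation}
This is the quantum version of the uniformly convex anharmonic crystal of \cite{BLL}. An example is $W_i(r)=\frac12|r|^2+a\sqrt{1+|r|^2}$ with any $a\ge0$. The potential $V$ serves to confine the centre of mass. The spectral gap lies between $m$ and $\kappa m$ (see Section \ref{sec:limit}), and the regime of interest is $m\to0$.

\subsubsection*{Earlier work}

For harmonic systems the area law has been proved for gapped lattices and more general graphs \cite{PEDC,CEPD,CE}, for half-spaces in gapless lattices \cite{CEP}, and for disordered systems \cite{NSS,BSW}. For interacting bosons it has been proved for gapped chains \cite{ATBSW,KK}, including $\phi^4$ chains.

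Results for spin systems in higher dimensions, such as \cite{VMV,AAG}, assume a spectral gap. Without a gap, the area law holds for ground states that are built as tensor networks \cite{VWPC}. It also holds up to logarithmic factors under hypotheses on the density of states or the heat capacity \cite{Mas,BC}. For interacting scalar fields it is supported by perturbative and renormalisation group computations \cite{MFS,Her}.

We know of no earlier proof for anharmonic oscillators in dimension $d\ge2$ beyond perturbation theory, and of none in the gapless regime.

\subsubsection*{Results}

\begin{theorem}[Area law, uniformly in the gap]\label{thm:main}
Let $d\ge2$, and assume \eqref{eq:crystal} and \eqref{eq:crystal-ass} with $L^{-1}\le m\le(4\kappa)^{-1}$. There is $C<\infty$, depending only on $d$, $n$ and $\kappa$, such that
\[
C^{-1}|\partial A|\le S(A)\le C\,|\partial A|\qquad\text{for all }A\subset\Lambda .
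\]
\end{theorem}

The shape of $A$ is arbitrary, and there is no logarithmic correction. For larger $m$ the upper bound follows from Theorem \ref{thm:pinned}. The condition $d\ge2$ is necessary, since the entropy of the harmonic chain diverges as $m\to0$ \cite{ECP}. Since $C$ does not depend on $m$, we can remove the pinning.

\begin{corollary}[The unpinned crystal]\label{cor:limit}
Let $d\ge2$, fix $W_1,\dots,W_d$ as in \eqref{eq:crystal-ass}, and take $V(r)=|r|^2/(2L^2)$. Every sequence $L\to\infty$ has a subsequence along which $\rho_A$ converges in trace norm for all finite $A\subset\Z^d$. The entropies of the limits satisfy $C^{-1}|\partial A|\le S(A)\le C|\partial A|$.
\end{corollary}

Two restrictions remain. We need convexity, so double-well potentials and general gapped Hamiltonians are not covered. Theorem \ref{thm:main} also needs the upper bound on $\nabla^2W_i$, which excludes quartic Fermi--Pasta--Ulam couplings.

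\subsubsection*{Method of proof}

We follow an idea of Khudiakova, Maas and Pedrotti \cite{KMP}. They drive two Langevin diffusions by one Brownian motion, so that the difference is a differentiable path which convexity controls almost surely. The resulting $L^\infty$-transport bounds improve when the convexity is anisotropic. They convert these bounds into Fisher information estimates for a model in quantitative genetics.

We apply this scheme to the measure $\Psi^2$, which is strongly log-concave by a theorem of Brascamp and Lieb \cite{BL}. For the crystal it is very anisotropic: the convexity of a Fourier mode is comparable to its frequency. The proof has three parts.

First, we bound $S(A)$ in terms of the Fisher information that $q''$ carries about $q'$ (Theorem \ref{thm:criterion}). This uses Caffarelli's contraction theorem \cite{Caf} and E.~Milman's observation \cite{Mil} that contractions compare whole spectra.

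Second, we express this information through the coupling. The drift $\nabla\log\Psi$ is not local. However, the difference of the coupled diffusions solves a weak form of the linearised equation of motion, which is local (Lemma \ref{lem:coupling}).

Third, we estimate the difference almost surely. The smallest convexity constant suffices for Theorem \ref{thm:pinned}, whereas Theorem \ref{thm:main} uses all of them (Proposition \ref{prop:aniso}).

Related couplings and representations are familiar for classical gradient models \cite{FS,HS}, and weighted estimates for $\nabla^2\log\Psi$ go back to Sj\"ostrand \cite{Sjo}. We also borrow the exponential weights of Combes and Thomas \cite{CT}, and the volume contraction argument from the theory of attractors \cite{Tem}.

\subsection{Structure of the paper}

Section \ref{sec:general} contains the general entropy criterion, the coupling estimates and the proof of Theorem \ref{thm:pinned}. In Section \ref{sec:crystal} we apply them to the crystal, proving the upper bound in Theorem \ref{thm:main} and Corollary \ref{cor:limit}. The lower bound is proved in Section \ref{sec:lower}. Section \ref{sec:ground} supplies two auxiliary results on ground states.

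\subsection{Notation and preliminaries}

A function $\chi\colon\Lambda\to\R$ acts on $\X$ by multiplication. We write $P_A$ for multiplication by $\one_A$, $\X_A$ for its range, and $P_x=P_{\{x\}}$. The operator and Hilbert--Schmidt norms of a matrix are $\|\cdot\|$ and $\|\cdot\|_{\HS}$. We set
\[
u=-\log\Psi,\qquad R=\nabla^2u,\qquad \mu(\mathrm dq)=\Psi(q)^2\dd q,\qquad b=|\partial A| .
\]
We use the following classical facts. Parts (i) and (ii) come from the Brascamp--Lieb inequality \cite[Thm.~4.1]{BL}, applied also to exponential tilts, and from the Cram\'er--Rao inequality. Part (iii) is Caffarelli's theorem for a general Gaussian; see \cite{Caf} and \cite[Thm.~1.1]{KM}.

\begin{lemma}\label{lem:classical}
Let $\nu=e^{-\varphi}$ be a probability density on $\R^N$, and suppose that $\varphi(q)-\frac12\ip{q,Mq}$ is convex for some $M\succ0$. Let $\bar q$ and $\Sigma$ be the mean and covariance of $\nu$.
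\begin{enumerate}[(i)]
\item For $h\in C^1\cap L^2(\nu)$ we have $\Var_\nu h\le\int\ip{\nabla h,M^{-1}\nabla h}\dd\nu$.
\item We have $\Sigma\pleq M^{-1}$ and $\log\int e^{\ip{a,q-\bar q}}\dd\nu\le\frac12\ip{a,M^{-1}a}$ for all $a$. If $\varphi\in C^2$ and $\nabla^2\varphi\pleq M'$, then $\Sigma\pgeq(M')^{-1}$.
\item $\nu$ is the image of the centred Gaussian with covariance $M^{-1}$ under a map that is $1$-Lipschitz for the Euclidean norm.
\end{enumerate}
\end{lemma}

The next lemma is a matrix version of \cite[Thm.~6.1]{BL}. We prove it in Section \ref{sec:ground}.

\begin{lemma}[Log-concavity of the ground state]\label{lem:ground}
Suppose that $U\in C^2(\X)$ satisfies
\begin{equation}\label{eq:H}
\Omega^2\pleq\nabla^2U\pleq\bar\kappa^2\Omega^2
\end{equation}
for a matrix $\Omega\succ0$ and a constant $\bar\kappa\geq1$. Then $u\in C^3(\X)$ and $\Omega\pleq R(q)\pleq\bar\kappa\,\Omega$ for all $q$.
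\end{lemma}

\section{Entanglement of log-concave ground states}\label{sec:general}

In this section we assume \eqref{eq:H}. Fix $A\subset\Lambda$ with $A\neq\emptyset,\Lambda$. For $h\in\X$ define the seminorm
\[
\|h\|_{A^c}=\sup\big\{\ip{w,h}:\ w\in\X_{A^c},\ \ip{w,\Omega w}\le1\big\}.
\]
Its square is the quadratic form of the inverse of the block $\Omega_{A^cA^c}$, evaluated at $P_{A^c}h$. Clearly $\|h\|_{A^c}\le|\Omega^{-1/2}h|$. Both area laws will follow from a criterion involving the quadratic form
\[
\cN_A(v)=\frac14\int\big\|[R(q),P_A]v\big\|_{A^c}^2\,\mu(\mathrm dq),\qquad v\in\X,
\]
and the increasing function
\begin{equation}\label{eq:g}
g(a)=(1+a)\log(1+a)-a\log a=\inf_{\beta>0}\big\{\beta a-\log(1-e^{-\beta})\big\},\qquad a\ge0 .
\end{equation}

\begin{theorem}\label{thm:criterion}
Let $\nu_1\ge\nu_2\ge\cdots$ be the eigenvalues of $\cN_A$ with respect to the inner product $\ip{\cdot,\Omega\,\cdot}$. Then
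\[
S(A)\le\sum_jg(\nu_j).
\]
\end{theorem}

\begin{proof}
\textit{Step 1: the Fisher information.}
Let $\mu_A=e^{-2u_A}$ be the marginal of $\mu$ on $\X_A$. For $v\in\X_A$, let $\tilde v$ minimise $\ip{\tilde v,\Omega\tilde v}$ subject to $P_A\tilde v=v$, and denote the minimum by $\ip{v,\Omega_Av}$. The map $v\mapsto\tilde v$ is linear. The function $u(q)-\frac12\ip{q',\Omega_Aq'}$ is convex by Lemma \ref{lem:ground}. Hence, by Pr\'ekopa's theorem, so is $u_A(q')-\frac12\ip{q',\Omega_Aq'}$. Put
\[
\cI(v)=\int(\partial_vu-\partial_vu_A)^2\dd\mu,\qquad v\in\X_A .
\]
Differentiating under the integral shows that $\partial_vu_A$ is the conditional mean of $\partial_vu$ given $q'$. The conditional law of $q''$ satisfies the hypothesis of Lemma \ref{lem:classical} with $M=2\Omega_{A^cA^c}$. Therefore
\[
\cI(v)\le\frac12\int\|Rv\|_{A^c}^2\dd\mu=2\,\cN_A(\tilde v),
\]
where we used that $[R,P_A]\tilde v-Rv\in\X_A$. Let $a_1\ge a_2\ge\cdots$ be the eigenvalues of $\cI$ with respect to $2\Omega_A$. The min-max principle gives $a_j\le\nu_j$. From now on we use linear coordinates on $\X_A$ in which $2\Omega_A$ is the identity and $\cI$ is diagonal.

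\smallskip
\textit{Step 2: the variational principle.}
Division by $e^{-u_A}$ is unitary from $L^2(\X_A)$ to $L^2(\mu_A)$. It takes $\rho_A$ to
\[
\rho=\int|f_{q''}\rangle\langle f_{q''}|\dd q'',\qquad f_{q''}(q')=e^{u_A(q')-u(q',q'')}.
\]
Fix numbers $\beta_j>0$. Let $\cL$ be the self-adjoint operator on $L^2(\mu_A)$ associated with the closure of the form $\sum_j\beta_j\int|\partial_jh|^2\dd\mu_A$ on $C_c^\infty$. By cut-off and mollification, the form domain contains every $C^1$ function $h$ with $h,\nabla h\in L^2(\mu_A)$. Since $\partial_jf_{q''}=(\partial_ju_A-\partial_ju)f_{q''}$, we obtain $\Tr\rho\cL=\sum_j\beta_ja_j$. The Gibbs variational principle gives
\begin{equation}\label{eq:gibbs}
S(A)\le\sum_j\beta_ja_j+\log\Tr e^{-\cL}.
\end{equation}

\textit{Step 3: comparison of spectra.}
In the variables $z_j=\beta_j^{-1/2}q'_j$, the form of $\cL$ is $\int|\nabla h|^2\dd\mu_A$, and $\mu_A$ satisfies the hypothesis of Lemma \ref{lem:classical} with $M=\operatorname{diag}(\beta_j)$. So $\mu_A$ is the image of the Gaussian $\gamma$ with covariance $M^{-1}$ under a $1$-Lipschitz map $\Phi$. The map $h\mapsto h\circ\Phi$ is an isometry from $L^2(\mu_A)$ into $L^2(\gamma)$, and it does not increase the Dirichlet integral.

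By the min-max principle, as in \cite{Mil}, the ordered eigenvalues of $\cL$ dominate those of the Ornstein--Uhlenbeck operator of $\gamma$. The latter are the sums $\sum_jk_j\beta_j$ with integers $k_j\ge0$. Hence $\Tr e^{-\cL}\le\prod_j(1-e^{-\beta_j})^{-1}$. Insert this in \eqref{eq:gibbs} and optimise over the $\beta_j$ using \eqref{eq:g}.
\end{proof}

For a non-negative quadratic form $\cN$ and a subspace $F\subset\X$, let $\tr_F\cN=\sum_i\cN(v_i)$, where $(v_i)$ is a basis of $F$ that is orthonormal for $\ip{\cdot,\Omega\,\cdot}$. This quantity increases with $F$. We will use the criterion in the following form.

\begin{corollary}\label{cor:tails}
Let $K\ge2$. Suppose that there are subspaces $F_0=\X,F_1,F_2,\dots$ such that
\[
\codim F_j\le K^jb\qquad\text{and}\qquad\tr_{F_j}\cN_A\le Kb\,e^{-j/K}\qquad\text{for all }j\ge0 .
\]
Then $S(A)\le C_Kb$, where $C_K$ depends only on $K$.
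\end{corollary}

\begin{proof}
If $b=0$, then $\cN_A=0$ and $S(A)=0$. Otherwise, split the indices into $I_0=\{i\le Kb\}$ and $I_j=\{K^jb<i\le K^{j+1}b\}$ for $j\ge1$. Cauchy's interlacing theorem gives $\sum_{i\in I_j}\nu_i\le\tr_{F_j}\cN_A$. For $i\in I_j$ take $\beta=(j+1)\log(2K)$ in \eqref{eq:g}, and use $-\log(1-e^{-\beta})\le2e^{-\beta}$. This yields
\[
S(A)\le b\sum_{j\ge0}\Big((j+1)\log(2K)\,Ke^{-j/K}+2^{-j}\Big).\qedhere
\]
\end{proof}

\subsection{Synchronous coupling}

Let $(B_t)$ be a standard Brownian motion in $\X$. For all $q\in\X$ we solve the Langevin equation with this same noise:
\[
\mathrm dX_t^q=-\nabla u(X_t^q)\dd t+\mathrm dB_t,\qquad X_0^q=q .
\]
The drift is globally Lipschitz by Lemma \ref{lem:ground}, and $\mu$ is invariant. The noise cancels in the difference of two solutions. This difference is therefore $C^1$ in time, and
\begin{equation}\label{eq:contract}
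|X_t^q-X_t^{\tilde q}|\le e^{-\omega_1t}|q-\tilde q| ,
\end{equation}
where $\omega_1\le\omega_2\le\cdots$ are the eigenvalues of $\Omega$. For each Brownian path, $X^q_t-B_t$ solves an ordinary differential equation. Hence $X_t^q$ is differentiable in $q$, and its Jacobian $J_t$ solves
\[
\dot J_t=-R(X_t^q)J_t,\qquad J_0=I .
\]

We call an $\X$-valued process $Y$ \emph{admissible} if it is adapted with $C^1$ paths, $Y_0$ is deterministic, and $|Y_t|+|\dot Y_t|\le Ce^{-ct}$ for some deterministic $C,c>0$. For example, $Jv=(J_tv)_{t\ge0}$ is admissible. For admissible $Y$ and $Z$ put
\[
\cE_q(Y,Z)=\E\int_0^\infty\Big(\ip{\dot Y_t,\dot Z_t}+\ip{Y_t,\nabla^2U(X_t^q)Z_t}\Big)\dd t .
\]

\begin{lemma}\label{lem:coupling}
For all $q,v\in\X$ and every admissible $Y$,
\begin{equation}\label{eq:weak}
\ip{Y_0,R(q)v}=\cE_q(Y,Jv).
\end{equation}
Consequently, if $t\mapsto\chi_t\in\R^\Lambda$ is $C^1$ and bounded with bounded derivative, and if $Z=Jv$ and $Y=Jw$, then
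\begin{equation}\label{eq:comm}
\ip{w,[R(q),\chi_0]v}=\cE_q(\chi Z,Y)-\cE_q(\chi Y,Z).
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalue equation says that $\frac12\Delta_qu-\frac12|\nabla u|^2+U$ is constant. Its gradient is $\frac12\Delta_q\nabla u-R\nabla u=-\nabla U$. By It\^o's formula,
\begin{equation}\label{eq:ito}
\mathrm d\,\nabla u(X_t^q)=-\nabla U(X_t^q)\dd t+R(X_t^q)\dd B_t .
\end{equation}
Let $Z^h=X^{q+hv}-X^q$, so that $\dot Z^h=\nabla u(X^q)-\nabla u(X^{q+hv})$. Apply the product rule to $\ip{Y_t,\dot Z^h_t}$. The stochastic integral is a martingale, because $R$ and $Y$ are bounded. Taking expectations and letting $t\to\infty$, we find
\[
\ip{Y_0,\nabla u(q+hv)-\nabla u(q)}
=\E\int_0^\infty\Big(\ip{\dot Y_t,\dot Z_t^h}+\ip{Y_t,\nabla U(X_t^{q+hv})-\nabla U(X_t^q)}\Big)\dd t .
\]
Divide by $h$ and let $h\to0$. Dominated convergence applies by \eqref{eq:contract}, since $R$ and $\nabla^2U$ are bounded and continuous. This proves \eqref{eq:weak}. Applying \eqref{eq:weak} to each term on the right of \eqref{eq:comm} proves that identity.
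\end{proof}

\subsection{Isotropic case}

For pinned oscillators we take $\Omega=I$. The coupling then contracts almost surely in a family of weighted norms.

\begin{proposition}\label{prop:weighted}
Let $U$ be as in Theorem \ref{thm:pinned}, and assume that each $V_x$ is $C^2$ with bounded Hessian. Define $\eta>0$ by $D\kappa^2(\cosh\eta-1)=\frac34$. If $\phi\colon\Lambda\to\R$ satisfies $|\phi_x-\phi_y|\le\eta$ on every edge, then, almost surely,
\[
|e^\phi J_tv|\le e^{-t/2}|e^\phi v|\qquad\text{for all }t\ge0,\ v\in\X .
\]
\end{proposition}

\begin{proof}
The off-diagonal blocks of $\nabla^2U$ are those of $\nabla^2U_0$, and have norm at most $\kappa^2$. Since $\nabla^2U$ is symmetric, every $z\in\X$ satisfies
\[
\ip{e^\phi z,\nabla^2U\,e^{-\phi}z}=\sum_{x,y}\cosh(\phi_x-\phi_y)\ip{z_x,(\nabla^2U)_{xy}z_y}\ge\tfrac14|z|^2 .
\]
Apply \eqref{eq:weak} with $Y=e^{2\phi}Jv$, and write $z_t=e^\phi J_tv$. For every $q$ and $v$ we get
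\[
\ip{e^{2\phi}v,R(q)v}\ge\E\int_0^\infty\big(|\dot z_t|^2+\tfrac14|z_t|^2\big)\dd t
\ge-\E\int_0^\infty\ip{z_t,\dot z_t}\dd t=\tfrac12|e^\phi v|^2 .
\]
Using this deterministic inequality at the point $X_t^q$, with the vector $J_tv$, gives $\frac{\mathrm d}{\mathrm dt}|z_t|^2\le-|z_t|^2$ along every path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinned}]
\textit{Step 1.} Assume first that each $V_x$ is $C^2$ with bounded Hessian. Then \eqref{eq:H} holds with $\Omega=I$ and some $\bar\kappa$, which will not enter the estimates. Let $\Gamma$ be the set of endpoints of the edges in $\partial A$, and let $G_j=\{x:\dist(x,\Gamma)\ge j\}$. Identity \eqref{eq:comm} with $\chi_t\equiv\one_A$ reads
\[
[R(q),P_A]=\E\int_0^\infty J_t^{\mathsf T}\,[\nabla^2U_0(X_t^q),P_A]\,P_\Gamma J_t\dd t .
\]
Proposition \ref{prop:weighted} with $\phi=-\eta\min\{\dist(\cdot,\Gamma),j\}$ gives $\|P_\Gamma J_tP_{G_j}\|\le e^{-t/2-\eta j}$. This matrix has rank at most $2nb$. Also $\|J_t\|\le e^{-t}$, and the commutator inside the integral has norm at most $2\kappa^2$. Hence
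\[
\big\|[R(q),P_A]P_{G_j}\big\|_{\HS}\le2\kappa^2\sqrt{2nb}\;e^{-\eta j}\qquad\text{for all }q .
\]
The subspaces $F_j=\X_{G_j}$ therefore satisfy $\tr_{F_j}\cN_A\le2n\kappa^4b\,e^{-2\eta j}$. Moreover $F_0=\X$ and $\codim F_j\le2nb(D+1)^j$. Corollary \ref{cor:tails} gives the claim.

\smallskip
\textit{Step 2.} For general $V_x$, Lemma \ref{lem:approx} provides potentials as in Step 1, with the same $U_0$, whose ground states converge to $\Psi$ in $L^2$. Their reduced density matrices converge in trace norm. The entropy is lower semicontinuous for this convergence \cite{Weh}, so the bound passes to the limit.
\end{proof}

\subsection{Anisotropic case}

For the crystal we have $\omega_1=m$, and \eqref{eq:contract} gives no decay as $m\to0$. However, only a few directions contract this slowly. The next bound takes every eigenvalue of $\Omega$ into account, and is an equality for the harmonic potential $\frac12|\Omega q|^2$.

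\begin{proposition}\label{prop:aniso}
Almost surely, for all $t\ge0$,
\[
\|J_t\Omega^{-1/2}\|_{\HS}^2\le\tr\big(\Omega^{-1}e^{-2t\Omega}\big).
\]
\end{proposition}

\begin{proof}
The exterior power $\wedge^kJ_t$ solves a linear equation whose generator is minus the additive action of $R(X_t^q)$ on $\wedge^k\X$. This action is symmetric. Its smallest eigenvalue is the sum of the $k$ smallest eigenvalues of $R(X_t^q)$, which is at least $\omega_1+\dots+\omega_k$. Hence $\|\wedge^kJ_t\|\le e^{-t(\omega_1+\dots+\omega_k)}$. If $s_1\ge s_2\ge\cdots$ are the singular values of $J_t\Omega^{-1/2}$, then
\[
\prod_{j\le k}s_j\le\|\wedge^kJ_t\|\,\|\wedge^k\Omega^{-1/2}\|\le\prod_{j\le k}\omega_j^{-1/2}e^{-t\omega_j}\qquad\text{for all }k .
\]
Weak logarithmic majorisation implies weak majorisation of the squares \cite[Ch.~II]{Bha}. Thus $\sum_js_j^2\le\sum_j\omega_j^{-1}e^{-2t\omega_j}$.
\end{proof}

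\section{Applications to the anharmonic crystal}\label{sec:crystal}

In this section and the next we work under the assumptions of Theorem \ref{thm:main}. Constants $C,c>0$ depend only on $d$, $n$ and $\kappa$.

For an edge $e=(x,y)$ with $y=x+e_i$, put $\delta_ef=f_y-f_x$ and $\bar f_e=\frac12(f_x+f_y)$. We write $|\delta f|^2=\sum_e|\delta_ef|^2=\ip{f,-\Delta f}$, where $\Delta$ is the lattice Laplacian. Let $Q_r(x)$ be the closed ball of radius $r$ for the $\ell^\infty$-distance on the torus.

Condition \eqref{eq:H} holds with $\bar\kappa=\kappa$ and
\[
\Omega=(m^2-\Delta)^{1/2}.
\]
We now index the eigenvalues of $\Omega$ by the momenta $p\in(\frac{2\pi}L\Z)^d\cap(-\pi,\pi]^d$. They are
\[
\omega_p=\Big(m^2+4\sum_i\sin^2(p_i/2)\Big)^{1/2},
\]
each with multiplicity $n$. In particular $\|\Omega\|\le C$. Since $\omega_p\ge\max\{m,c|p|\}$, $d\ge2$ and $m\ge1/L$,
\begin{equation}\label{eq:IR}
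L^{-d}\sum_p\omega_p^{-3/2}\le C .
\end{equation}
This is the only point at which the assumption $d\geq2$ is essential.

\subsection{A commutator estimate}

For $\chi\colon\Lambda\to\R$ define the seminorm
\[
\|\chi\|_*^2=\int\big\|\Omega^{-1/2}[R(q),\chi]\,\Omega^{-1/2}\big\|_{\HS}^2\,\mu(\mathrm dq).
\]
It vanishes on constants. Below, $|\chi|$ denotes the $\ell^2$-norm.

\begin{proposition}\label{prop:comm}
For all $\chi\colon\Lambda\to\R$ and all $T>0$,
\[
\|\chi\|_*^2\le C\,T^{1/2}\big(|\delta\chi|^2+T^{-2}|\chi|^2\big).
\]
\end{proposition}

\begin{proof}
\textit{Step 1: the response at one site.}
The ground state is unique, so $u$ and $\mu$ are translation invariant. So are $\Omega$ and the law of the Brownian motion. Hence
\[
\theta(t)=\int\E\|P_xJ_t\Omega^{-1/2}\|_{\HS}^2\,\mu(\mathrm dq)
\]
does not depend on $x$. Average over $x$, and use Proposition \ref{prop:aniso}, the bound $e^{-2s}\le s^{-1/2}$ and \eqref{eq:IR}. This gives
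\begin{equation}\label{eq:theta}
\theta(t)\le nL^{-d}\sum_p\omega_p^{-1}e^{-2t\omega_p}\le Ct^{-1/2}.
\end{equation}

\textit{Step 2: splitting the commutator.}
Fix $q$, and let $Z=Jv$ and $Y=Jw$. For an edge $e$ in direction $i$, write $W_e''=\nabla^2W_i(\delta_eX_t^q)$. We apply \eqref{eq:comm} with $\chi_t=e^{-t/T}\chi$, using the product rule $\delta_e(\chi Z)=\bar\chi_e\,\delta_eZ+(\delta_e\chi)\bar Z_e$. All terms in which $\chi_t$ is not differentiated cancel, including those that contain $V$. What remains is
\[
\ip{w,[R(q),\chi]v}=\cB_q(v,w)-\cB_q(w,v),
\]
where
\[
\cB_q(v,w)=\E\int_0^\infty e^{-t/T}\Big(-\frac1T\ip{\chi Z_t,\dot Y_t}+\sum_e(\delta_e\chi)\,\ip{\bar Z_{t,e},W_e''\,\delta_eY_t}\Big)\dd t .
\]
By \eqref{eq:weak} and Lemma \ref{lem:ground},
\[
\E\int_0^\infty\Big(|\dot Y_t|^2+\sum_e\ip{\delta_eY_t,W_e''\delta_eY_t}\Big)\dd t\le\cE_q(Y,Y)=\ip{w,R(q)w}\le\kappa\ip{w,\Omega w}.
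\]
The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:CS}
\sup_{\ip{w,\Omega w}\le1}\cB_q(v,w)^2
\le\kappa\,\E\int_0^\infty e^{-2t/T}\Big(T^{-2}|\chi Z_t|^2+\kappa^2\sum_e(\delta_e\chi)^2|\bar Z_{t,e}|^2\Big)\dd t .
\end{equation}

\textit{Step 3: summation.}
Let $(v_j)$ be a basis of $\X$ that is orthonormal for $\ip{\cdot,\Omega\,\cdot}$. The left side of \eqref{eq:CS} equals $\sum_i\cB_q(v,v_i)^2$. Moreover $\sum_j|P_xJ_tv_j|^2=\|P_xJ_t\Omega^{-1/2}\|_{\HS}^2$. Sum \eqref{eq:CS} over $v=v_j$ and integrate in $q$ to obtain
\[
\|\chi\|_*^2\le4\int\sum_{i,j}\cB_q(v_j,v_i)^2\,\mu(\mathrm dq)
\le4\kappa\big(T^{-2}|\chi|^2+\kappa^2|\delta\chi|^2\big)\int_0^\infty e^{-2t/T}\theta(t)\dd t .
\]
By \eqref{eq:theta}, the last integral is at most $CT^{1/2}$.
\end{proof}

We need two consequences. The first concerns the local averages
\[
\chi^{T}(x)=(2T+1)^{-d}\sum_{h\in\{-T,\dots,T\}^d}\one_A(x+h),\qquad T=0,1,2,\dots
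\]

\begin{lemma}\label{lem:average}
We have $\|\one_A\|_*^2\le Cb$, and $\|\chi^T\|_*^2\le CbT^{-1/2}$ for $T\ge1$.
\end{lemma}

\begin{proof}
Shifting $A$ by $h$ changes $\one_A$ by at most $|h|_1b$ in $\ell^1$-norm. Also $\sum_e|\delta_e\chi^T|\le b$ and $\max_e|\delta_e\chi^T|\le(2T+1)^{-1}$. Hence
\[
|\chi^T-\one_A|^2\le dTb,\qquad|\delta\chi^T|^2\le\frac b{2T+1}.
\]
Proposition \ref{prop:comm} now gives $\|\one_A-\chi^1\|_*^2\le Cb$, and $\|\chi^T-\chi^{2T}\|_*^2\le CbT^{-1/2}$ for $T\ge1$. As $T\to\infty$, the function $\chi^T$ converges to a constant. Summing the seminorms over the scales $T,2T,4T,\dots$ proves both bounds.
\end{proof}

The second consequence bounds the influence of distant sites. Let $F(x,r)$ be the space of those $v\in\X$ that vanish on $Q_r(x)$, and put
\[
\tau(r)=\tr_{F(x,r)}\Big(v\mapsto\int|P_xRv|^2\dd\mu\Big).
\]
By translation invariance, $\tau(r)$ does not depend on $x$.

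\begin{lemma}\label{lem:far}
For all integers $r\ge1$ we have $\tau(3r)\le Cr^{-3/2}$.
\end{lemma}

\begin{proof}
We may assume $2r+1\le L$, since otherwise $F(x,3r)=\{0\}$. Let $\chi$ be equal to $1$ on $Q_r(0)$, vanish outside $Q_{2r}(0)$, and satisfy $0\le\chi\le1$ and $|\delta_e\chi|\le1/r$. Proposition \ref{prop:comm} with $T=r$ gives $\|\chi\|_*^2\le Cr^{d-3/2}$.

Let $x\in Q_r(0)$. Then $F(x,3r)\subset F(0,2r)$. For $v\in F(0,2r)$ we have $\chi v=0$, and so $P_xRv=-P_x[R,\chi]v$. Summing over $x\in Q_r(0)$,
\[
(2r+1)^d\,\tau(3r)\le\int\big\|[R,\chi]\Omega^{-1/2}\big\|_{\HS}^2\dd\mu\le\|\Omega\|\,\|\chi\|_*^2\le Cr^{d-3/2}.\qedhere
\]
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
We verify the hypotheses of Corollary \ref{cor:tails}. For $F_0=\X$, Lemma \ref{lem:average} gives $\tr_{\X}\cN_A\le\frac14\|\one_A\|_*^2\le Cb$.

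\smallskip
\textit{Step 1: neighbourhoods of the boundary.}
For an integer $T\ge1$, let $\Lambda_T$ be the set of sites $x$ such that $Q_T(x)$ meets both $A$ and $A^c$. Such a cube contains an edge of $\partial A$, so $|\Lambda_T|\le CbT^d$. The function $\zeta=\one_A-\chi^T$ is supported in $\Lambda_T$, and $|\zeta(x)|\le1$ for all $x$.

Let $w\in\X_{A^c}$. Each $x\in\Lambda_T$ is joined to $A$, where $w$ vanishes, by a path in $Q_T(x)$ of length at most $dT$. Hence $|w_x|^2\le dT\sum_{e\subset Q_T(x)}|\delta_ew|^2$. Since $-\Delta\pleq\Omega^2\pleq C\Omega$, summation over $x$ gives
\begin{equation}\label{eq:poincare}
|\zeta w|^2\le CT^{d+1}|\delta w|^2\le CT^{d+1}\ip{w,\Omega w}.
\end{equation}

\textit{Step 2: the trace away from the boundary.}
For $j\ge1$ put $T=2^j$ and $r=T^{2d}$. Let $F_j$ be the space of those $v$ that vanish on $\Lambda_{T+3r}$. Then
\[
\codim F_j\le Cb\,2^{2d^2j},\qquad F_j\subset F(x,3r)\quad\text{for all }x\in\Lambda_T .
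\]
For $v\in F_j$ we have $\zeta v=0$. Therefore
\[
\ip{w,[R,P_A]v}=\ip{w,[R,\chi^T]v}-\ip{\zeta w,Rv}.
\]
Taking the supremum over $w\in\X_{A^c}$ with $\ip{w,\Omega w}\le1$ and using \eqref{eq:poincare}, we find
\[
\big\|[R,P_A]v\big\|_{A^c}^2\le2\big|\Omega^{-1/2}[R,\chi^T]v\big|^2+CT^{d+1}\sum_{x\in\Lambda_T}|P_xRv|^2 .
\]
Integrate against $\mu$ and take the trace over $F_j$. Lemmas \ref{lem:average} and \ref{lem:far} give
\[
\tr_{F_j}\cN_A\le C\|\chi^T\|_*^2+CT^{d+1}|\Lambda_T|\,\tau(3r)
\le Cb\big(T^{-1/2}+T^{2d+1}T^{-3d}\big)\le Cb\,2^{-j/2}.
\]
Corollary \ref{cor:tails} now applies with a constant $K$ that depends only on $d$, $n$ and $\kappa$.
\end{proof}

\subsection{Removing the pinning}\label{sec:limit}

Let $\Sigma$ be the covariance matrix of $\mu$. By Lemmas \ref{lem:classical} and \ref{lem:ground},
\begin{equation}\label{eq:cov}
(2\kappa\Omega)^{-1}\pleq\Sigma\pleq(2\Omega)^{-1}.
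\end{equation}

\begin{remark}
The spectral gap of $H$ is the infimum of $\frac12\int|\nabla f|^2\dd\mu\,/\Var_\mu f$. It is at least $m$ by Lemma \ref{lem:classical}(i). Taking for $f$ a component of $\sum_xq_x$ and using \eqref{eq:cov} shows that it is at most $\kappa m$. In Corollary \ref{cor:limit} the gap is thus of order $1/L$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
Here $m=1/L$. Taking expectations in \eqref{eq:ito} for the stationary process gives $\int\nabla U\dd\mu=0$. Since $\sum_x\partial_{q_x}U=m^2\sum_xq_x$, translation invariance shows that $\mu$ is centred. By \eqref{eq:cov} and \eqref{eq:IR}, we have $\int|q_x|^2\dd\mu\le C$. Integration by parts gives
\[
\int|\partial_{q_x}\Psi|^2\dd q=\int|\partial_{q_x}u|^2\dd\mu=\frac12\int\tr R_{xx}\dd\mu\le C .
\]
So, for a fixed finite $A$, the states $\rho_A$ have uniformly bounded energy with respect to $\sum_{x\in A}(-\Delta_{q_x}+|q_x|^2)$. Such a set of states is relatively compact in trace norm, and the entropy is continuous on its closure \cite{Weh,Win}. A diagonal argument gives the subsequence. Both bounds of Theorem \ref{thm:main}, of which the lower one is proved in the next section, pass to the limit.
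\end{proof}

\section{The lower bound}\label{sec:lower}

The lower bound uses only \eqref{eq:cov}, log-concavity and translation invariance.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
We may assume $A\ne\emptyset,\Lambda$. Let $\mathsf I$ be the mutual information of $q'$ and $q''$ under $\mu$. Measuring $q''$ prepares an ensemble of states on $A$ with average $\rho_A$. Holevo's bound \cite{Hol}, applied to finite partitions of the two position spaces, gives $S(A)\ge\mathsf I$.

\smallskip
\textit{Step 1: reduction to the covariance.}
Let $\bar q$ be the mean of $\mu$, and put
\[
\xi=\Sigma_{AA}^{-1/2}(q'-\bar q'),\qquad\upsilon=\Sigma_{A^cA^c}^{-1/2}(q''-\bar q''),\qquad\Theta=\E[\xi\upsilon^{\mathsf T}].
\]
Then $\|\Theta\|\le1$. By Lemma \ref{lem:classical}(ii) and \eqref{eq:cov}, we have $\E e^{\ip{a,\xi}}\le e^{\kappa|a|^2/2}$ for all $a$, and likewise for $\upsilon$. Let $\tilde\upsilon$ be an independent copy of $\upsilon$, and let $G$ be an independent standard Gaussian vector. For $s=1/(2\kappa^2)$,
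\[
\E e^{s\ip{\xi,\Theta\tilde\upsilon}}\le\E e^{\kappa s^2|\Theta\tilde\upsilon|^2/2}=\E e^{\sqrt\kappa\,s\ip{G,\Theta\tilde\upsilon}}
\le\E e^{\kappa^2s^2|\Theta^{\mathsf T}G|^2/2}\le e^{\kappa^2s^2\|\Theta\|_{\HS}^2}.
\]
The last step uses $\kappa^2s^2\le\frac12$. The variational formula for relative entropy, tested with $s\ip{\xi,\Theta\upsilon}$, now gives
\[
\mathsf I\ge(s-\kappa^2s^2)\|\Theta\|_{\HS}^2=\frac{\|\Theta\|_{\HS}^2}{4\kappa^2}.
\]
Let $\Pi=\Sigma^{-1}$, so that $2\Omega\pleq\Pi\pleq2\kappa\Omega$. From $\Pi\Sigma=I$ we get $\Sigma_{AA^c}\Sigma_{A^cA^c}^{-1}=-\Pi_{AA}^{-1}\Pi_{AA^c}$, and the same identity with $A$ and $A^c$ exchanged. Hence
\[
\|\Theta\|_{\HS}^2=\tr\big(\Pi_{AA}^{-1}\Pi_{AA^c}\Pi_{A^cA^c}^{-1}\Pi_{A^cA}\big)
\ge\|\Pi\|^{-2}\|\Pi_{AA^c}\|_{\HS}^2\ge c\,\|[\Pi,P_A]\|_{\HS}^2 .
\]

\textit{Step 2: Fourier analysis.}
The matrix $\Pi$ is translation invariant. Its symbol $\widehat\Pi(p)$ is a Hermitian $n\times n$ matrix with $2\omega_p\pleq\widehat\Pi(p)\pleq2\kappa\omega_p$. Let $\alpha_k$ be the coefficients of $\one_A$ in the orthonormal Fourier basis. By Plancherel's theorem,
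\[
\|[\Pi,P_A]\|_{\HS}^2=\sum_k\gamma(k)^2|\alpha_k|^2,
\qquad
\gamma(k)^2=L^{-d}\sum_p\|\widehat\Pi(p+k)-\widehat\Pi(p)\|_{\HS}^2 ,
\]
while $b=|\delta\one_A|^2\le d\sum_k|k|_\infty^2|\alpha_k|^2$. It remains to show that $\gamma(k)\ge c|k|_\infty$.

Given $k\ne0$, let $j=\lceil\pi/(2|k|_\infty)\rceil$. Then $\pi/2\le j|k|_\infty\le\pi$. Put $\varepsilon=(4\kappa\sqrt d)^{-1}$. If $|p|_\infty\le\varepsilon$, then $\omega_p\le m+\sqrt d\,\varepsilon\le(2\kappa)^{-1}$ and $\omega_{p+jk}\ge1$. For such $p$ we therefore have
\[
\widehat\Pi(p+jk)-\widehat\Pi(p)\pgeq I .
\]
These $p$ make up a fraction at least $(\varepsilon/2\pi)^d$ of all momenta, so $\gamma(jk)\ge c$. The triangle inequality gives $\gamma(jk)\le j\gamma(k)\le\pi\gamma(k)/|k|_\infty$, which completes the proof.
\end{proof}

\section{Ground states of convex potentials}\label{sec:ground}

We finally prove the two auxiliary results used above. The first proof follows the method of Brascamp and Lieb \cite{BL}.

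\begin{proof}[Proof of Lemma \ref{lem:ground}]
Since $U\in C^2$, Schauder estimates give $\Psi\in C^3$, and hence $u\in C^3$. We may assume that $U$ has its minimum at $0$ and that $U(0)=0$. For $M\succ0$ put
\[
\psi_M(q)=e^{-\ip{q,Mq}/2},\qquad U_M(q)=U(q)-\tfrac12|Mq|^2 .
\]
Let $\xi$ solve $\mathrm d\xi_s=-M\xi_s\dd s+\mathrm dB_s$ with $\xi_0=0$. The Feynman--Kac and Girsanov formulas give
\[
\frac{(e^{-tH}\psi_M)(q)}{\psi_M(q)}=e^{-t\tr M/2}\;\E\exp\Big(-\int_0^tU_M\big(e^{-sM}q+\xi_s\big)\dd s\Big).
\]
If $M=\Omega$, then $U_M$ is convex and non-negative. The right side is then log-concave in $q$: approximate the integral by Riemann sums, and apply Pr\'ekopa's theorem and bounded convergence. If $M=\bar\kappa\Omega$, then $U_M$ is concave, and the right side is log-convex by H\"older's inequality.

Let $\lambda_0$ be the ground state energy. As $t\to\infty$, the function $e^{-t(H-\lambda_0)}\psi_M$ converges in $L^2$ to a positive multiple of $\Psi$. The convergence is also uniform, because $e^{-H}$ is bounded from $L^2$ to $L^\infty$. So $\Psi/\psi_\Omega$ is log-concave and $\Psi/\psi_{\bar\kappa\Omega}$ is log-convex, as claimed.
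\end{proof}

\begin{lemma}\label{lem:approx}
Let $U$ be as in Theorem \ref{thm:pinned}. There are smooth convex functions $V_x^k$ with bounded Hessians such that the ground states $\Psi_k$ for the potentials $U^k=U_0+\sum_xV_x^k(q_x)$ converge to $\Psi$ in $L^2(\X)$.
\end{lemma}

\begin{proof}
Let $V_x^k$ be the Moreau envelope $r\mapsto\inf_z\{V_x(z)+\frac k2|r-z|^2\}$, convolved with an even mollifier of radius $1/k$. These functions are smooth and convex with bounded Hessians. They converge to $V_x$ locally uniformly, and they lie above a common affine function. Hence $U^k\ge\frac14|q|^2-C$, with $C$ independent of $k$.

Testing with functions in $C_c^\infty$ shows that the ground state energies satisfy $\limsup_k\lambda_0^k\le\lambda_0$. Thus $\int(|\nabla\Psi_k|^2+|q|^2\Psi_k^2)$ is bounded, and $(\Psi_k)$ is relatively compact in $L^2$. Any limit point is non-negative and normalised. By weak lower semicontinuity and Fatou's lemma, its energy for $U$ is at most $\lambda_0$. It is therefore equal to $\Psi$.
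\end{proof}

\end{document}
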